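# The smoothed growth factor of Gaussian elimination with complete pivoting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the growth factor of Gaussian elimination with complete pivoting on $n\times n$ matrices
$$A=\bar A+\sigma G,$$
where $\|\bar A\|\le1$ and $G$ has iid standard Gaussian entries. For $\sigma\le n^{-a}$, with $a>0$ fixed, we show that for the worst choice of $\bar A$ the logarithm of the growth factor is typically of order
$$\Lambda\log\Big(1+\frac{\log^2n}{\Lambda}\Big),\qquad \Lambda=\log(n/\sigma).$$
In particular, inverse polynomial noise lowers the worst-case growth $n^{\Theta(\log n)}$ to $n^{\Theta(\log\log n)}$, and does not make it polynomial. This answers a question of Sankar, Spielman and Teng. The upper bound propagates invertibility along a short chain of nested submatrices. The lower bound holds for every small perturbation, and comes from matrices whose pivot choices measure the perturbation and cancel its effect.

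## 1. Introduction

We write $f=O(g)$, $f\ll g$ or $g\gg f$ when $|f|\le Cg$, and $f\asymp g$ when $f\ll g\ll f$. The letters $C,c$ stand for positive constants that may change between appearances. Constants are absolute unless a dependence is displayed. Matrices are real, logarithms are natural, and arithmetic is exact.

### 1.1. Background

A step of Gaussian elimination selects a nonzero entry, the *pivot*, and replaces the matrix by the Schur complement of that entry. *Partial pivoting* selects an entry of largest modulus in the leftmost column. *Complete pivoting* selects an entry of largest modulus in the whole matrix. If $\pi_1,\pi_2,\dots$ are the pivots found by complete pivoting on $A$, the *growth factor* is
$$\rho(A)=\frac{\max_t|\pi_t|}{\|A\|_{\max}},\qquad \|A\|_{\max}=\max_{i,j}|a_{ij}|.$$
In Wilkinson's error analysis [13], $\log\rho(A)$ governs the number of digits that elimination can lose. Whether $\rho(A)$ is always polynomial in $n$ was open for over sixty years, until Shah and Urschel [8] showed that it is not.

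### 1.2. The smoothed model

A worst-case example says less about computation if a slight change of the data destroys it. Smoothed analysis therefore adds noise to the input.

**Definition 1.1 (Smoothed growth factor).** For $\sigma\in(0,1]$, let $\rho(n,\sigma)$ be the supremum, over $n\times n$ matrices $\bar A$ with $\|\bar A\|\le1$, of the median of $\rho(\bar A+\sigma G)$.

Sankar, Spielman and Teng [7, Section 7] asked how likely a perturbation of an arbitrary matrix is to have large growth under complete pivoting. We address their question in the following form.

**Question A.** How large is $\rho(n,\sigma)$? In particular, is it bounded by a polynomial in $n$ and $1/\sigma$?

### 1.3. Previous results

Two theorems describe the worst case.

**Theorem 1.2 (Wilkinson [13]).** *Every nonzero $n\times n$ matrix satisfies $\rho(A)\le 2n^{\frac12+\frac14\log n}$.*

**Theorem 1.3 (Shah–Urschel [8]).** *There are $n\times n$ matrices with $\rho(A)\ge n^{(\frac1{16}-o(1))\log_2n}$.*

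Bisain, Edelman and Urschel [1] lowered the constant $\frac14$ in Theorem 1.2.

Smoothed bounds are known for other pivoting rules. Without pivoting, the growth is polynomial in $n/\sigma$ with high probability [7]. For partial pivoting, Sankar [6] proved the bound $(n/\sigma)^{O(\log n)}$, and Huang and Tikhomirov [3] proved a polynomial bound when $\bar A=0$. Urschel [11] recently obtained $n^{O(1)}\sigma^{-O(\log\log n)}$ for general $\bar A$. Spielman and Yu [9] showed that partial pivoting on $G$ has growth $n^{1/2+\varepsilon}$ with at least inverse quasi-polynomial probability.

For complete pivoting and general $\bar A$, we know of no earlier improvement on the worst-case upper bound, and of no superpolynomial lower bound under inverse polynomial noise.

### 1.4. New results

Put
$$\Lambda=\log(n/\sigma),\qquad \Phi(n,\sigma)=\Lambda\log\Big(1+\frac{\log^2n}{\Lambda}\Big).$$

**Theorem 1.4 (Upper bound).** *Let $n\ge2$, $\sigma\in(0,1]$ and $\|\bar A\|\le1$. Except with probability $O(n^{-2})$,*
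$$\rho(\bar A+\sigma G)\le\exp\big(C\Phi(n,\sigma)\big).$$

Our main result shows that this is attained, even when the perturbation is chosen with the aim of reducing the growth.

**Theorem 1.5 (Main result).** *Fix $a>0$. Let $n\ge n_0(a)$ and $0<\sigma\le n^{-a}$. There is an $n\times n$ matrix $\bar A$ with $\|\bar A\|\le1$ such that*
$$\rho(\bar A+E)\ge\exp\big(c(a)\Phi(n,\sigma)\big)\qquad\text{whenever }\|E\|_{\max}\le\sqrt\sigma,$$
*however ties are broken.*

We have $\|\sigma G\|_{\max}\le\sqrt\sigma$ except with probability $2n^2e^{-n^a/2}$. This gives the answer to Question A.

**Corollary 1.6.** *For $n\ge n_0(a)$ and $\sigma\le n^{-a}$ we have $\log\rho(n,\sigma)\asymp_a\Phi(n,\sigma)$. In particular,*
$$\rho(n,n^{-a})=n^{\Theta_a(\log\log n)}.$$

Thus growth $n^{\Omega(\log n)}$ survives the noise exactly when $\sigma\le n^{-\Omega(\log n)}$.

**Remark 1.7 (Other perturbations and rules).** Theorem 1.5 makes no distributional assumption, so it also covers the zero-preserving perturbations asked about in [7]. In our examples, all entries of maximal modulus lie in the leftmost column until the large pivot has appeared. The lower bound therefore holds as well for partial pivoting, and for rook pivoting with the search started in the leftmost column.

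**Remark 1.8 (Limitations).** We do not identify the constant in the exponent. Nor do we claim that Theorem 1.4 is sharp for $\sigma=n^{-o(1)}$, where the noise has much larger norm than $\bar A$.

### 1.5. Ideas of the proof

*Nested submatrices.* Our proof of the upper bound resembles Cook's method for structured random matrices [2]. He finds blocks that are well invertible under arbitrary polynomially bounded shifts, and lifts this property along nested submatrices by Schur complements, paying a polynomial factor at each link. He also shrinks union bounds by fixing the kernel of a submatrix through conditioning.

We work with the nested submatrices spanned by the pivots. Rows and columns that have not yet been selected can be deleted without changing the earlier selections. Hence a link with $m$ pivots costs a union bound over only $n^{2m}$ choices. This leaves $O(\sqrt m)$ small singular values, which a link of length $O(\sqrt m)$ can repair. The same balance underlies the work on partial pivoting in [3, 11]. We stop at length $e^{\sqrt\Lambda}$, where Theorem 1.2 takes over.

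*Amplifiers.* For the lower bound we make the loss at every link real. Given a matrix $X$, we build a polynomially larger matrix whose elimination produces roughly $\gamma X$, for a large number $\gamma$. The obstacle to repeating this is that relative errors are also multiplied by $\gamma$.

*Correction by pivot choices.* The amplified errors act by mixing the columns of $X$. Upper triangular mixing does not change which row wins a column, so only the lower triangular part needs correction. We replace a pivot row by a family of nearly tied rows, whose winner records a digit of the error. Later comparisons can read this digit, and together the winning rows subtract the error from the Schur complement. The idea that pivoting can carry out a computation goes back to Vavasis [12].

### 1.6. Organization of the paper

Section 2 collects lemmas on singular values and factorizations. Theorem 1.4 is proved in Section 3. Section 4 constructs the amplifiers, and Section 5 proves Theorem 1.5.

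### 1.7. Notation

We write $\|\cdot\|$ for the Euclidean and operator norms. Let $\nu_\varepsilon(Z)$ be the number of eigenvalues of $Z^{\mathsf T}Z$ below $\varepsilon^2$.

For a square matrix $B$, let $B^{(t)}$ be the Schur complement of its leading $t\times t$ block, with the original indices retained. We call $B$ *completely pivoted* if the leading entry of each $B^{(t)}$ is nonzero and of maximal modulus. We write $B=L\Delta U$, where $L$ and $U$ are unit lower and upper triangular and $\Delta=\operatorname{diag}(\pi_t)$. If $b_s$ is row $s$ of $B$ and $v_t$ is column $t$ of $U^{-1}$, then
$$v_t\in e_t+\operatorname{span}(e_1,\dots,e_{t-1}),\qquad b_sv_t=0\ \ (s<t),\qquad b_tv_t=\pi_t. \tag{1.1}$$

Suppose the columns of a matrix are eliminated in order. Multiplying the matrix on the right by an invertible upper triangular $R$ multiplies each Schur complement on the right by a trailing block of $R$. The transposed statement holds for rows.

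## 2. Preliminaries

### 2.1. Small singular values

In this subsection all dimensions are at most $n$. A *noisy matrix* is a fixed matrix plus iid $N(0,\sigma^2)$ entries. Set
$$t_0=\sigma n^{-10},\qquad \vartheta=t_0/4n.$$
The first lemma is a standard overcrowding estimate; compare [3, 5].

**Lemma 2.1.** *If $Z$ is a square noisy matrix and $q\ge1$ is an integer, then $\mathbb P(\nu_{t_0}(Z)\ge q)\le n^{-8q^2}$.*

*Proof.* On this event there is a matrix $P$ with $q$ orthonormal rows and $\|PZ\|\le t_0$. Choose $q$ columns $I$ of $P$ maximizing $|\det P_I|$. By Cramer's rule the entries of $P_I^{-1}P$ are bounded by 1, so $\|P_I^{-1}\|\le n$. Considering $P_I^{-1}PZ$, we see that each row of $Z$ indexed by $I$ is within $nt_0$ of the span of the rows outside $I$.

That span has codimension at least $q$. For fixed $I$ the event therefore has probability at most $(nt_0/\sigma)^{q^2}=n^{-9q^2}$. There are at most $n^q$ choices of $I$. ∎

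**Lemma 2.2 (Appending rows).** *Let $Z$ be obtained from a fixed matrix $Z_1$ by appending a noisy matrix $Z_2$ with $m$ rows. Let $\varepsilon\in(0,1]$. Outside an event of probability $n^{-8q^2}$, the bound $\|Z_2\|\le n$ implies*
$$\nu_{\vartheta\varepsilon}(Z)\le(\nu_\varepsilon(Z_1)-m)_++q-1.$$

*Proof.* Let $V$ be the span of the right singular vectors of $Z_1$ with singular value at least $\varepsilon$. Put $b=\min(m,\nu_\varepsilon(Z_1))$. Apply Lemma 2.1 to $b$ rows of $Z_2$, restricted to a fixed $b$-dimensional subspace of $V^\perp$. Outside the exceptional event, there is $V'\subset V^\perp$ of dimension at least $b-q+1$ on which $\|Z_2x'\|\ge t_0\|x'\|$.

Let $x+x'\in V\oplus V'$ be a unit vector. If $\|x\|\ge\vartheta$, then $\|Z_1(x+x')\|\ge\vartheta\varepsilon$, because $Z_1x\perp Z_1x'$. Otherwise
$$\|Z_2(x+x')\|\ge\tfrac34t_0-n\vartheta\ge\vartheta\varepsilon.$$
So $\nu_{\vartheta\varepsilon}(Z)$ is at most the codimension of $V\oplus V'$. ∎

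### 2.2. Factorizations and random projections

Let $\Gamma(Z)$ be the least $\Gamma$ such that $Z=PQ^{\mathsf T}$ with all rows of $P$ and $Q$ of squared norm at most $\Gamma$. This is the usual $\gamma_2$ factorization norm. It is subadditive, and it is bounded both by the largest row norm and by the largest column norm of $Z$.

**Lemma 2.3 (Balanced factorization).** *Let $Z$ be an invertible $n\times n$ matrix with $\Gamma(Z)\le\Gamma$. Then $Z=PQ^{\mathsf T}$ for square $P,Q$ whose rows have squared norm at most $\Gamma+1$, and*
$$\|P^{-1}\|^2,\ \|Q^{-1}\|^2\le(n\Gamma+1)\|Z^{-1}\|.$$

*Proof.* Take $Z=P_0Q_0^{\mathsf T}$ as in the definition. Let $S=(P_0P_0^{\mathsf T}+I)^{1/2}$ and $S'=(Q_0Q_0^{\mathsf T}+I)^{1/2}$. Their rows have squared norm at most $\Gamma+1$, and their inverses are contractions. The matrix $S^{-1}ZS'^{-1}$ is a contraction whose inverse has norm at most $(n\Gamma+1)\|Z^{-1}\|$. If its singular value decomposition is $O\Sigma O'^{\mathsf T}$, take $P=SO\Sigma^{1/2}$ and $Q=S'O'\Sigma^{1/2}$. ∎

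We also need a form of the Johnson–Lindenstrauss lemma [4]. Here $\Omega_S$ consists of the columns of $\Omega$ indexed by $S$.

**Lemma 2.4.** *Let $\mathcal X\subset\mathbb R^n$ have at most $4n^2$ elements, let $\delta\in(0,1)$, and suppose $k\ge C\delta^{-2}\log(2nk)$. There is an $n\times k$ matrix $\Omega$ with $\|\Omega\|^2\le n$ such that*
$$\Big|\,\|x^{\mathsf T}\Omega_S\|^2-\frac{|S|}k\|x\|^2\Big|\le\delta\|x\|^2$$
*for every $x\in\mathcal X$ and every interval $S\subset[k]$. If $k\ge n$, then also $\Omega\Omega^{\mathsf T}=I$.*

*Proof.* Let $N=\max(n,k)$, and let $\Omega$ be $\sqrt{N/k}$ times the $n\times k$ corner of an $N\times N$ Haar orthogonal matrix. For unit $x$, the variable $\|x^{\mathsf T}\Omega_S\|^2$ has the law of
$$\frac Nk\cdot\frac{\sum_{s\in S}g_s^2}{\sum_{s\le N}g_s^2}$$
with iid standard Gaussians $g_s$. Bernstein's inequality for the two sums shows that each required estimate fails with probability at most $4e^{-c\delta^2k}$. Take a union bound. ∎

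## 3. Invertibility of the pivot blocks: Proof of Theorem 1.4

If $\Lambda\ge\log^2n$, then $\Phi\asymp\log^2n$ and Theorem 1.2 suffices. We assume that $\Lambda<\log^2n$ and that $n$ is large.

Let $A=\bar A+\sigma G$. Almost surely its minors are nonzero and have distinct moduli, so no ties occur. Except with probability $O(n^{-2})$,
$$\|A\|\le n,\qquad \|A\|_{\max}\ge\sigma n^{-2}. \tag{3.1}$$
Let $A_r$ be the submatrix of $A$ on the first $r$ pivot rows and pivot columns.

**Lemma 3.1 (One link).** *Fix $r\ge0$ and $m\ge1$ with $r+m\le n$, and fix $\varepsilon\in(0,1]$. Then*
$$\mathbb P\big(\|A\|\le n,\ \ \nu_\varepsilon(A_r)\le m,\ \ \nu_{\vartheta^2\varepsilon}(A_{r+m})>2\sqrt m\big)\le2n^{-6m}.$$

*Proof.* Fix a set $I$ of $m$ rows and a set $I'$ of $m$ columns. Delete them, run $r$ steps of complete pivoting, and call the resulting pivot block $Z_0$. Condition on the undeleted entries. The entries in rows $I$ or columns $I'$ are still independent Gaussians.

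Suppose $\nu_\varepsilon(Z_0)\le m$, and put $q=\lceil\sqrt m\rceil$. Border $Z_0$ by the columns $I'$ to get $Z_1$, and then by the rows $I$ to get $Z$. Lemma 2.2 applied to the transposes gives $\nu_{\vartheta\varepsilon}(Z_1^{\mathsf T})\le q-1$, that is, $\nu_{\vartheta\varepsilon}(Z_1)\le m+q-1$. A second application gives
$$\nu_{\vartheta^2\varepsilon}(Z)\le2q-2\le2\sqrt m.$$
These conclusions hold on $\{\|A\|\le n\}$ outside an event of probability $2n^{-8m}$.

If $I,I'$ are the rows and columns selected at steps $r+1,\dots,r+m$ on $A$, deleting them does not alter the first $r$ steps. In that case $Z_0=A_r$ and $Z=A_{r+m}$, up to ordering. Sum over the at most $n^{2m}$ pairs $I,I'$. ∎

Put $m_j=4\lceil e^{\sqrt\Lambda}\rceil^{2^j}$ and $b=m_0$, so that $2\sqrt{m_j}=m_{j-1}$. Let $H\ge1$ be minimal with $m_H\ge n$. Then
$$H\ll\log(1+\log^2n/\Lambda).$$
Except with probability $O(n^{-2})$, (3.1) holds and the event of Lemma 3.1 fails for all $r,m$ and all $\varepsilon=\vartheta^{2j}$ with $0\le j<H$. We restrict to this outcome.

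Any $r\in[n]$ can be written as $m'+m_{j-1}+\dots+m_1$ with $1\le j\le H$ and $1\le m'\le m_j$. Start from the empty block and add links of these lengths, in this order. We obtain
$$\nu_{\vartheta^{2H}}(A_r)\le b.$$
Thus $A_r^{-1}$ is the sum of a matrix of rank at most $b$ and a matrix of norm at most $\vartheta^{-2H}$. Consequently, every Schur complement in the elimination has at most $b$ singular values exceeding
$$\Theta=n+n^2\vartheta^{-2H}.$$

Let $T=|\pi_k|$ be the largest pivot modulus, and let $g$ be the bound of Theorem 1.2 in dimension $2b$. Note that $\log g\ll\Lambda$. Any run of consecutive pivots arises from complete pivoting on a square submatrix of a Schur complement. Hence $|\pi_t|\ge T/g$ whenever $k-2b<t\le k$. If $k\le2b$, this gives $\rho(A)\le g$.

Otherwise, take the Schur complement after $k-2b$ steps, and its submatrix on the next $2b$ pivot rows and columns. The entries of this submatrix are bounded by $T$, and its determinant is, up to sign, the product of those pivots. Therefore
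$$(T/g)^{2b}\le(nT)^b\,\Theta^b.$$
This gives $T\le n\Theta g^2$. By (3.1), $\log\rho(A)\ll H\Lambda\ll\Phi(n,\sigma)$. ∎

## 4. Growth from exact data: Amplifiers

### 4.1. A single channel

The growth in the next lemma is that of Theorem 1.3, with an unspecified constant. We also need control of the intermediate Schur complements and of the inverse triangular factors, so we give a full construction.

**Lemma 4.1.** *Let $J\ge1$ be an integer. Put $r=J(J+1)/2$, $p_k=(5/4)^k$ and $\gamma=p_r$. There is an $\ell\times\ell$ matrix $Y=L\Delta U$, with $e^J\le\ell\le e^{CJ}$, whose indices are divided into consecutive intervals, called phases $0,\dots,r$, such that the following hold.*

1. *Phase $r$ is one index, with pivot $\gamma$. For $k<r$, the first index $o_k$ of phase $k$ has pivot $-\frac34p_k$, which at that moment is the only nonzero entry in its row and column. The other indices of phase $k$ have pivot $p_k$.*
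2. *Let $k<r$. Eliminate the phases before $k$ and an initial part of phase $k$, containing a proportion $\theta\in[0,1]$ of its indices other than $o_k$. The Schur complement is*
$$\Delta_k+\theta\Delta_{k+1}+E,\qquad\|E\|_{\max}\le p_k/100.$$
*Here $\Delta_k$ is the diagonal matrix carrying the pivots of the remaining indices of phase $k$, and $E$ vanishes at the diagonal positions of phase $k$.*
3. $\|L^{-1}\|,\|U^{-1}\|\le\ell^C\gamma$.

*Proof.* We construct the phases backwards, starting from the matrix $(1)$.

*One extension.* Let $Z$ be an invertible $n\times n$ matrix with $\Gamma(Z)\le\Gamma$, where $\Gamma\ge1$. By Lemma 2.3, write $\frac54Z=PQ^{\mathsf T}$ with squared row norms at most $3\Gamma$ and
$$\|P^{-1}\|^2,\|Q^{-1}\|^2\le3n\Gamma\|Z^{-1}\|.$$
Apply Lemma 2.4 with $\delta=10^{-6}/\Gamma$ to the rows $P_i,Q_j$ and the vectors $P_i\pm Q_j$. This gives an $n\times w$ matrix $\Omega$, provided
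$$w\ge C\Gamma^2\log(2nw). \tag{4.1}$$
Define
$$Z^+=\Big(-\frac34\Big)\oplus\begin{pmatrix}I_w&\Omega^{\mathsf T}Q^{\mathsf T}\\-P\Omega&\frac54Z-P\Omega\Omega^{\mathsf T}Q^{\mathsf T}\end{pmatrix}.$$

Taking singletons in Lemma 2.4 shows that the entries of $P\Omega$ and $Q\Omega$ are bounded by $\sqrt{6\Gamma\delta}\le1/300$. After $s$ pivots of $I_w$ have been eliminated, the last diagonal block is
$$\tfrac54Z-P\Omega_{(s,w]}\Omega_{(s,w]}^{\mathsf T}Q^{\mathsf T},$$
and the other remaining entries are unchanged. By polarization, this block is within $1/300$ of $\frac sw\cdot\frac54Z$ entrywise. It equals $\frac54Z$ when $s=w$.

In particular, $Z^+$ is within $1/300$ of the diagonal matrix of its first $w+1$ pivots. Since $\frac1{300}(1+\frac54)\le\frac1{100}$, any $r$ successive extensions give a matrix satisfying (1) and (2).

*The dimension.* The rows of $P\Omega$ and $Q\Omega$ have squared norm at most $6\Gamma$. Summing over blocks gives
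$$\Gamma(Z^+)\le1+2\sqrt{6\Gamma}+8\Gamma\le14\Gamma.$$
If $w\ge n$, the last block vanishes and $\Gamma(Z^+)\le6\sqrt\Gamma$.

Fix a large integer $\beta$. In round $j=1,\dots,J$ perform $j$ extensions, the first with $w=\beta^{6j}$ and the others with $w=\beta^{5j}$. Suppose that $n\le\beta^{6j}$ and $\Gamma\le\beta^{2j}$ at the start of round $j$, as holds for $j=1$. The first extension lowers the bound on $\Gamma$ to $\beta^{j+1}$, and each later one multiplies it by at most $14\le\beta$. Throughout the round we thus have $\Gamma\le\beta^{2j}$ and $n\le4\beta^{6j}$. This verifies (4.1) and the hypothesis for the next round. The final matrix $Y$ has size $\ell\in[\beta^{6J},4\beta^{6J}]$.

*The inverse.* The inverse of the second summand of $Z^+$ is
$$\begin{pmatrix}I-\Omega^{\mathsf T}\Omega&-\Omega^{\mathsf T}P^{-1}\\Q^{-\mathsf T}\Omega&\frac45Z^{-1}\end{pmatrix}.$$
As $n,\Gamma\le\ell$ at every stage,
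$$\|(Z^+)^{-1}\|\le\tfrac45\|Z^{-1}\|+2\sqrt{3\ell^3\|Z^{-1}\|}+\ell+2.$$
Induction gives $\|Y^{-1}\|\ll\ell^3$. By (1) and (2), the entries of $L\Delta$ and $\Delta U$ are $O(\gamma)$. Now (3) follows from $U^{-1}=Y^{-1}L\Delta$ and $L^{-1}=\Delta UY^{-1}$. ∎

### 4.2. Synchronized channels

On a direct sum of copies of $Y$, complete pivoting need not advance the copies together. We force this by sharing the indices $o_k$. The same lemma supplies the extra channels through which errors will be measured.

Put $\kappa=\lceil2\log_2\gamma\rceil$, and note that $\kappa\le r+1\le\ell$. A *triple* is $\chi=(i,j,u)$ with $1\le j<i\le d$ and $u\in[\kappa]$.

**Lemma 4.2.** *Suppose $\ell^2d^2\le\gamma/4$. There is a completely pivoted $m\times m$ matrix $B=L\Delta U$, with $m=M+d$ and $\ell\le m\le\ell^2d^2$, together with sets $T_\chi\subset[M]$ and indices $t_\chi\in[M]$ for all triples. These are pairwise disjoint, the sets precede the indices, and $t_{(i,j,u)}$ increases with $u$. With $\bar\gamma=\gamma/4m$ and the notation (1.1), the following hold.*

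1. $\|B\|_{\max}\le\frac34\le|\pi_t|\le\gamma$ *for all $t$, and* $B^{(M)}=\bar\gamma I_d$.
2. $\|L^{-1}\|,\|U^{-1}\|\le m^C\gamma$.
3. *For $\chi=(i,j,u)$ there is a unit upper triangular matrix $(c_{st})$ indexed by $T_\chi\cup\{t_\chi\}$, with entries bounded by 1 and inverse of norm at most $m^C\gamma$, such that for each $t$ in this set*
$$\Big\|\sum_{s\le t}c_{st}v_s-\mathbf 1_{t=t_\chi}v_{M+j}\Big\|\le2. \tag{4.2}$$
4. *Define the $d\times M$ matrix $W$ by*
$$b_{M+i}=\bar\gamma e_{M+i}^{\mathsf T}+\sum_{t\le M}W_{it}b_t. \tag{4.3}$$
*For $\chi=(i,j,u)$, column $t_\chi$ of $W$ is $e_i+e_j$, and the columns indexed by $T_\chi$ are multiples of $e_j$.*

Since $-W$ is a block of $L^{-1}$, we also have $\|W\|\le m^C\gamma$.

*Proof.* Delete all the $o_k$ from $Y$ to obtain $Y'=L'\Delta'U'$. By Lemma 4.1(1), this does not change the other entries of the Schur complements. Moreover, $L'^{-1}$ and $U'^{-1}$ are submatrices of the inverse factors of $Y$.

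Take one copy of $Y'$, called a *channel*, for each $j\in[d]$ and for each triple. Call the last index of a channel its *output*. Add a channel 0, equal to $Y$ with its last index deleted. Let $Y_\oplus$ be the direct sum, whose size $m$ is at most $\ell^2d^2$.

Order the indices phase by phase, with channel 0 first in each phase. Among the outputs, put the triples first, in increasing order of $u$, and then $1,\dots,d$. Let $t_\chi$ be the output of channel $\chi$ and $T_\chi$ its other indices.

Let $S$ be the unit lower triangular matrix that adds $\frac23$ of row $o_k$ to every other row of phase $k$, for each $k<r$. Put
$$B_0=SY_\oplus S^{\mathsf T}.$$
It has the same pivots as $Y_\oplus$. Each entry of one of its Schur complements combines at most four entries of the corresponding Schur complement of $Y_\oplus$. So during phase $k$ we may ignore $E$ in Lemma 4.1(2), at a cost of $p_k/25$ per entry. Leaving aside the output rows, we find the following.

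- Just before $o_k$ is eliminated, the nonzero entries lie in the block of phase $k$. They are the pivot $-\frac34p_k$ and entries equal to $-\frac12p_k$, $-\frac13p_k$ or $\frac23p_k$.
- Afterwards, the remaining diagonal entries of phase $k$ are exactly $p_k$. Let $\theta_0$ be the progress of channel 0, and $\theta\le\theta_0$ that of any channel. The entries in the block of phase $k+1$ are $p_{k+1}$ times $-\frac34\theta_0$, $-\frac12\theta_0$, $-\frac13\theta_0$ or $\theta-\frac13\theta_0$. Their moduli are at most $\frac{15}{16}p_k$.

In both cases the pivot remains maximal when the errors are restored. Entries in output rows are bounded by $1.3p_k$, and other entries in output columns by $p_k/25$.

To obtain $B$, first add column $M+j$ to column $t_\chi$ for each $\chi=(i,j,u)$. Then add row $t_\chi$ to row $M+i$ for each such $\chi$. Finally, divide all output rows by $4m$. These operations commute with the elimination of the phases $k<r$. During phase $k$ they leave all entries in output rows and columns below $0.65p_k$, so the pivots remain maximal.

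The Schur complement on the outputs changes from $\gamma I$ to
$$\bar\gamma\begin{pmatrix}I&0\\W_0&I_d\end{pmatrix},$$
where column $(i,j,u)$ of $W_0$ is $e_i+e_j$. Hence $B$ is completely pivoted and (1) holds.

For (3) take $(c_{st})=U'$, whose entries are bounded by 1 by Lemma 4.1(2). Let $v^0_t$ be the vectors (1.1) for $B_0$. Within each copy of $Y'$,
$$\sum_{s\le t}c_{st}v^0_s=S^{-\mathsf T}e_t.$$
The right side is $e_t-\frac23e_{o_k}$ in phase $k<r$, and is $e_t$ at the output. Passing to $B$ changes only the vectors
$$v_{t_\chi}=v^0_{t_\chi}+v^0_{M+j}-e_{M+j}.$$
This proves (4.2) and the bound on $U^{-1}$.

Lastly, in $B_0$ an output row $t$ is reduced to $\gamma e_t^{\mathsf T}$ using only its own channel and the rows $o_k$, with coefficients at most $m^C\gamma$. Following this identity through the three operations gives
$$\bar\gamma e_{M+j}^{\mathsf T}=b_{M+j}-\sum_{\chi=(j,\cdot,\cdot)}b_{t_\chi}-\sum_{\chi=(\cdot,j,\cdot)}b_{t_\chi}+z_j.$$
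Here $z_j$ combines the rows $o_k$ and the non-output rows of channel $j$ and of the channels $(\cdot,j,\cdot)$. This proves (4). The rows of $L^{-1}$ at the outputs are the coefficients of these reductions, and its other rows are the same as for $B_0$. This completes (2). ∎

## 5. Growth under perturbation: Proof of the main theorem

Fix a large $J$, and take $\gamma,\ell$ from Lemma 4.1. Put
$$h=\gamma^{-K},\qquad\alpha=h^{2/3},$$
where $K$ is a sufficiently large absolute constant.

### 5.1. High level proof of Theorem 1.5

The induction has to distinguish several kinds of error.

**Definition 5.1.** For $s\ge1$, an *$s$-perturbation* of a rectangular matrix $X$ is a matrix that, up to the order of its rows, has the form
$$\left(\ \begin{pmatrix}X+N\\E_1\end{pmatrix}(I+\eta)R\qquad E_2\ \right),$$
where $R$ is upper triangular and
$$\|N\|_{\max}\le sh^2,\qquad\|\eta\|\le sh,\qquad\|R-I\|,\ \|E_1\|_{\max},\ \|E_2\|_{\max}\le sh^{1/2}.$$
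There may be any number of *idle rows* $E_1$ and *idle columns* $E_2$.

We call $X$ *$(s,g)$-robust* if $\|X\|_{\max}\le1$ and the following holds for every $s$-perturbation, however ties are broken. Complete pivoting reaches a pivot of modulus at least $g$, and up to and including that step all entries of maximal modulus lie in the leftmost column.

**Lemma 5.2 (One level).** *There is an absolute constant $C_1\ge3$ with the following property. Let $X$ be $(s,g)$-robust with at most $d$ columns. Put $\mu=\ell^2d^2$, and suppose $\mu^{C_1}\le s\le\gamma$. Then there is an $(s\mu^{-C_1},\,g\gamma\mu^{-C_1})$-robust matrix with at most $\mu$ columns and at most $7\mu^2$ more rows than $X$.*

We postpone the proof to Section 5.2 and deduce the theorem.

Put
$$\Lambda'=\min(\Lambda,\log^2n),\qquad x=\frac{\log n}{\sqrt{\Lambda'}}\in\big[1,\sqrt{\log n}\,\big],$$
so that $\Phi\asymp\Lambda'(1+\log x)$. Take $J=\lfloor c_0\sqrt{\Lambda'}\rfloor$ with $c_0=c_0(a)$ small. Then $\log\gamma\asymp c_0^2\Lambda'$. Since $\log(1/\sigma)\ge a\Lambda/(1+a)$, we can ensure that
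$$\gamma\sqrt\sigma\le h^2. \tag{5.1}$$

Let $H$ be the largest integer with $\ell^{C_12^{H+2}}\le\min(n,\gamma)$. Using $\log\ell\ll J$ and $\log\gamma\gg J^2$, we get for large $n$
$$2^H\gg\min\Big(\frac{\log n}J,\ J\Big)\ge\frac{\sqrt x}{c_0}.$$
Thus $H\ge3+\frac12\log_2x$ if $c_0$ is small.

The $1\times1$ matrix $(1)$ is $(\gamma,\frac12)$-robust. Apply Lemma 5.2 $H$ times, with column bounds $d_0=1$ and $d_k=\ell^2d_{k-1}^2$. This is permitted because
$$\prod_{k=1}^Hd_k^{C_1}\le\ell^{C_12^{H+2}}\le\min(n,\gamma).$$
We obtain a $(1,\frac12\gamma^{H-1})$-robust matrix $X$ with at most $\min(n,\gamma)$ rows and columns.

Let $\bar A$ be $X/\gamma$, padded with zeros to size $n\times n$. Then $\|\bar A\|\le1$. If $\|E\|_{\max}\le\sqrt\sigma$, then by (5.1) the matrix $\gamma(\bar A+E)$ is a 1-perturbation of $X$ with entries bounded by 2. Therefore
$$\log\rho(\bar A+E)\ge(H-2)\log\gamma\gg_a\Lambda'(1+\log x)\gg\Phi(n,\sigma).\qquad∎$$

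### 5.2. Proof of Lemma 5.2

We may assume that $X$ has exactly $d$ columns. Take $B$ from Lemma 4.2, and put
$$s'=s\mu^{-C_1},\qquad\tau=2s'h.$$
If $C_1$ is large, the bounds $m^C\gamma$ in that lemma are at most $\gamma^2\le2^\kappa$.

We write $O^*(y)$ for a quantity bounded, entrywise in the case of a matrix, by $\gamma^Cy$, where $C$ **does not depend on $K$**. For large $K$, an error $O^*(h^p)$ is then negligible against $h^{p'}$ for each of the finitely many pairs $p>p'$ below. By Lemma 4.2, the leading blocks of $B$ have inverses $O^*(1)$.

#### Step 1: The matrix

Let $\mathcal T$ be the union of the sets $T_\chi\cup\{t_\chi\}$. For $\chi=(i,j,u)$ and $t\in T_\chi\cup\{t_\chi\}$, put $i(t)=i$ and define the mesh
$$h_t=\tau\quad(t\in T_\chi),\qquad h_{t_\chi}=2^{\kappa-u}\tau.$$
Thus $h\le h_t=O^*(h)$. Step $t$ of the elimination will select an integer $q_t$, and we write $x_t=h_tq_t$. For $t\notin\mathcal T$ put $x_t=0$.

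Define linear forms $y_\chi$ and $\hat\xi_t$ in the variables $x_s$ by
$$y_{(i,j,u)}=\sum_{u'\le u}x_{t_{(i,j,u')}},\qquad
\sum_{s\le t}c_{st}\hat\xi_s=\begin{cases}x_t,&t\in T_\chi,\\ y_\chi,&t=t_\chi,\end{cases} \tag{5.2}$$
where $s$ runs over $T_\chi\cup\{t_\chi\}$. By Lemma 4.2(3),
$$\hat\xi_t=x_t+\sum_{s<t}k_{ts}x_s$$
with fixed coefficients $k_{ts}=O^*(1)$.

For $t\in\mathcal T$ we define two row vectors, both $O^*(1)$. The first takes the measurement:
$$\varphi_t=e_{M+i(t)}^{\mathsf T}+\sum_{s<t}k_{ts}b_s.$$
The second records the result. We specify it on the basis $v_1,\dots,v_m$:
$$\psi_tv_s=\begin{cases}1,&t<s\le M,\\ \bar\gamma,&t=t_{(i,j,u)}\text{ and }s=M+j,\\0,&\text{otherwise.}\end{cases}$$

The *candidates* for step $t\in\mathcal T$ are the rows
$$f_{t,q}=b_t+\alpha\Big(2q\varphi_t-\frac{q^2h_t}{\pi_t}b_t\Big)+qh_t\psi_t,\qquad q\in\mathbb Z,\quad|q|\le3m. \tag{5.3}$$
For $t\in[M]\setminus\mathcal T$ the only candidate is $b_t$. Let $F$ consist of all candidates, together with the *inherited rows* $d^{-1}XB_{\rm out}$, where $B_{\rm out}$ is formed by the last $d$ rows of $B$.

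To break ties between different steps, put
$$\omega_t=1-\frac{\min(t,M+1)}{2(M+1)},\qquad D=\operatorname{diag}(\omega_1,\dots,\omega_m).$$
Let $D'$ multiply the candidates for step $t$ by $\omega_t$, and the inherited rows by $\frac12$. Our matrix is
$$X^+=D'FD.$$
Every candidate for step $t$ is $b_t+O^*(\alpha)$, so $\|X^+\|_{\max}\le1$. The dimensions are as claimed.

Let $A$ be an $s'$-perturbation of $X^+$. Extend $D'$ by ones on the idle rows. The first $m$ columns of $A$ can be written as
$$D'\,\tilde F(I+\eta)\,DR. \tag{5.4}$$
Here we have conjugated the original $\eta$ by $D$, so $\|\eta\|\le\tau$. The matrix $\tilde F$ consists of $F+N$, with $\|N\|_{\max}\le4s'h^2$, and of idle rows with entries at most $2s'h^{1/2}$.

#### Step 2: The location of the pivots

We claim that for $t\le M$, all entries of maximal modulus at step $t$ lie in column $t$ and in candidates for step $t$.

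Assume this for the earlier steps. The pivot block of $\tilde F(I+\eta)$ is then the leading block of $B$ plus $O^*(\alpha)$, so its inverse is $O^*(1)$. By the Schur complement formula, up to errors $O^*(h^{1/2})$, the current Schur complement of $A$ is as follows.

- A candidate for a step $s\ge t$ has entry $\omega_s\omega_{t'}B^{(t-1)}_{st'}$ in column $t'$.
- An inherited row has entry of modulus at most $\frac12\omega_{t'}|\pi_t|$ in column $t'$.
- Unused candidates for earlier steps, idle rows and idle columns vanish.

These estimates use only the identity of the earlier pivot rows, so the implied constants do not grow with $t$.

Since $B$ is completely pivoted, the candidates for step $t$ in column $t$ beat all other positions by at least
$$\omega_t(\omega_t-\omega_{t+1})|\pi_t|-O^*(h^{1/2})\ge\frac1{6m}-O^*(h^{1/2})>0.$$
This proves the claim.

Write $b_t+\delta_t$ for the row of $\tilde F$ selected at step $t$, and $q_t$ for its label when $t\in\mathcal T$. Then $\delta_t=O^*(\alpha)$.

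#### Step 3: What the pivots measure

For $t\in\mathcal T$ put $\xi_t=(\eta v_t)_{M+i(t)}$. We show by induction that
$$|\hat\xi_t-\xi_t|\le h_t. \tag{5.5}$$

Let $\tilde v_t\in e_t+\operatorname{span}(e_1,\dots,e_{t-1})$ be such that $w_t=(I+\eta)\tilde v_t$ is annihilated by $b_s+\delta_s$ for all $s<t$. By (5.4), step $t$ selects a candidate row $\tilde f$ of $\tilde F$ maximizing $|\tilde fw_t|$.

For $s<t\le M$, (1.1) gives $b_sv_t=0$, and also $\varphi_sv_t=0$ if $s\in\mathcal T$. Hence
$$\delta_sv_t=x_s+O^*(h^2).$$
In particular $(b_s+\delta_s)(I+\eta)v_t=O^*(h)$. Inverting the pivot block gives
$$\tilde v_t-v_t=O^*(h),\qquad w_t-v_t=O^*(h).$$
It follows that
$$b_sw_t=-\delta_sw_t=-x_s+O^*(\alpha h).$$
Since $\tilde v_t$ is supported in $[M]$, we also have $(w_t)_{M+i(t)}=\xi_t+O^*(h^2)$. Therefore
$$\varphi_tw_t=\zeta_t+O^*(\alpha h),\qquad\zeta_t:=\xi_t-\sum_{s<t}k_{ts}x_s.$$
Note that $\hat\xi_t-\xi_t=x_t-\zeta_t$.

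Now $b_tw_t=\pi_t+O^*(h)$ and $\psi_tw_t=O^*(h)$. By (5.3), the value on $w_t$ of the perturbed candidate with label $q$ is
$$b_tw_t+\alpha\frac{\zeta_t^2}{h_t}-\alpha h_t\Big(q-\frac{\zeta_t}{h_t}\Big)^2+O^*(h^2).$$
These values are positive, since $\pi_t\ge1$ for $t\in\mathcal T$. The error is negligible against $\alpha h_t\ge h^{5/3}$. Comparing with the integer nearest to $\zeta_t/h_t$, we conclude that $|q_t-\zeta_t/h_t|\le1$. This is (5.5), provided that integer is an available label. It remains to check that
$$|\zeta_t|\le3mh_t. \tag{5.6}$$

Let $t$ belong to $\chi=(i,j,u)$, and put $z_{ij}=(\eta v_{M+j})_{M+i}$. Applying row $M+i$ of $\eta$ to (4.2), and using (5.5) at earlier steps, gives
$$\Big|\xi_t+\sum_{s<t}c_{st}\hat\xi_s-\mathbf 1_{t=t_\chi}z_{ij}\Big|\le(m+2)\tau. \tag{5.7}$$

If $t\in T_\chi$, then $\zeta_t=\xi_t+\sum_{s<t}c_{st}\hat\xi_s$ by (5.2), and (5.6) follows.

If $t=t_\chi$, then (5.2) gives
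$$\zeta_t=\xi_t+\sum_{s<t}c_{st}\hat\xi_s-y_{(i,j,u-1)},$$
with $y_{(i,j,0)}=0$. We carry along in the induction the bound
$$|y_{(i,j,u)}-z_{ij}|\le2^{\kappa-u}\tau+(m+2)\tau. \tag{5.8}$$
It holds for $u=0$ because $\|v_{M+j}\|\le2^\kappa$. Its case $u-1$, together with (5.7), gives $|\zeta_t|\le2h_t+2(m+2)\tau\le3mh_t$. So (5.5) holds at $t$. Then (5.2) and (5.7) give (5.8) for $u$. This completes the induction.

#### Step 4: The Schur complement

For $j\in[d]$, let $\tilde v_{M+j}\in e_{M+j}+\operatorname{span}(e_1,\dots,e_M)$ be such that $w_{M+j}=(I+\eta)\tilde v_{M+j}$ is annihilated by all $M$ selected rows. Since $B^{(M)}$ is diagonal, both vectors equal $v_{M+j}+O^*(\alpha)$. Let $V$ have columns $w_{M+j}$, and put
$$Z=\bar\gamma^{-1}B_{\rm out}V=I+O^*(\alpha).$$

We show that the part of $Z$ below the diagonal is much smaller than $\alpha$. Let $i>j$. By (4.3) and the identity $b_tw_{M+j}=-\delta_tw_{M+j}$,
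$$Z_{ij}=z_{ij}-\bar\gamma^{-1}\sum_{t\le M}W_{it}\,\delta_tv_{M+j}+O^*(\alpha^2).$$
By (5.3), up to $O^*(h^2)$, there are only two kinds of nonzero terms $\delta_tv_{M+j}$.

- If $i(t)=j$, the term is $2\alpha q_t$. By Lemma 4.2(4), column $t$ of $W$ is supported on indices at most $j$, so $W_{it}=0$.
- If $t=t_{(i',j,u)}$, the term is $\bar\gamma x_t$, and $W_{it}=\mathbf 1_{i'=i}$.

Thus $Z_{ij}=z_{ij}-y_{(i,j,\kappa)}+O^*(h^{4/3})$. By (5.8),
$$|Z_{ij}|\le(m+4)\tau\qquad(i>j).$$
Let $R_0$ be the upper triangular part of $Z$, including the diagonal. Then
$$Z=(I+\eta')R_0,\qquad\|\eta'\|\le m^Cs'h,\qquad R_0=I+O^*(\alpha). \tag{5.9}$$
The bound on $\eta'$ contains no factor $\gamma$, which is what allows the construction to be repeated.

Put $V'=\bar\gamma^{-1}VZ^{-1}$. Then $B_{\rm out}V'=I$, and $\|V'\|\le m^C$ by Lemma 4.2(2). Let $R_1$ be the trailing $d\times d$ block of $R$. By (5.4), the first $d$ columns of the Schur complement of $A$ after $M$ steps are the unselected rows of
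$$\tfrac12\bar\gamma\,D'\tilde FV'\,(I+\eta')R_0R_1.$$
We divide this Schur complement by $\bar\gamma/4d$ and compare with Definition 5.1.

- The inherited rows become $(X+N')(I+\eta')R_0R_1$, where $N'$ consists of rows of $dNV'$. So $\|N'\|_{\max}\le m^Cs'h^2$.
- The matrix $R_0R_1$ is upper triangular and within $3s'h^{1/2}$ of $I$.
- An unused candidate differs by $O^*(\alpha)$ from a selected row, which annihilates $V'$. It becomes an idle row of size $O^*(\alpha)\le h^{1/2}$.
- The old idle rows now have size at most $m^Cs'h^{1/2}$.
- In an idle column, elimination subtracts from each entry a combination of the $M$ entries in the pivot rows. Up to the weights and errors $O^*(h^{1/2})$, the coefficients form a row of $d^{-1}XW$, a coordinate vector, or zero. They are at most $m^C\gamma$. After the division, the entries are at most $m^Cs'h^{1/2}$.

Together with (5.9), this shows that the Schur complement is $\bar\gamma/4d$ times an $m^Cs'$-perturbation of $X$. For large $C_1$ we have
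$$m^Cs'\le s,\qquad\bar\gamma/4d\ge\gamma\mu^{-C_1}.$$
The robustness of $X$, combined with Step 2, shows that $X^+$ is $(s',g\gamma\mu^{-C_1})$-robust. ∎
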